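# Self-similar solutions of the compressible Navier–Stokes equations for arbitrarily large radial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a viscous, heat-conducting ideal gas in $\mathbb R^d$, $d\ge3$. We prove that every radial scale-invariant initial state with positive density and nonnegative temperature generates a forward self-similar solution. Germain and Iwabuchi had obtained such solutions for two special families of small data. We also continue their smooth family to every initial Mach number, determine the behaviour at the centre, and construct a viscous blast wave of any energy in dimension two.

## 1. Introduction

Consider
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla(R\rho\theta)=\operatorname{div}\mathbb T,\\
&\partial_t(\rho e)+\operatorname{div}\big((\rho e+R\rho\theta)u\big)=\kappa\Delta\theta+\operatorname{div}(\mathbb Tu),
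\end{aligned}\tag{1.1}
$$
where $e=\frac12|u|^2+c_v\theta$ and $\mathbb T=\mu(\nabla u+\nabla u^T)+\lambda(\operatorname{div}u)I$. The constants satisfy only
$$R,\ c_v,\ \kappa,\ \mu>0,\qquad 2\mu+d\lambda\ge0 .$$
Put $\nu=2\mu+\lambda$. The radial scale-invariant data are
$$
(\rho,u,\theta)|_{t=0}=\Big(P_\infty,\ U_\infty\frac{x}{|x|^2},\ \frac{\Theta_\infty}{|x|^2}\Big).\tag{1.2}
$$
We look for solutions
$$\rho=P(r),\qquad u=\frac{U(r)}{\sqrt t}\frac{x}{|x|},\qquad\theta=\frac{\Theta(r)}{t},\qquad r=\frac{|x|}{\sqrt t}.$$
Write
$$
w=\frac r2-U,\qquad D=U'+\frac{d-1}rU,\qquad p=RP\Theta,\qquad G=\nu D-p,
$$
$$
\Phi=2\mu\frac{d-1}{d}\Big(U'-\frac Ur\Big)^2+\Big(\lambda+\frac{2\mu}d\Big)D^2\ \ge 0 .
$$
With $\Delta=\partial_r^2+\frac{d-1}r\partial_r$, system (1.1) becomes
$$wP'=PD,\tag{1.3a}$$
$$G'=-P\big(\tfrac12U+wU'\big),\tag{1.3b}$$
$$\kappa\Delta\Theta+c_vP(w\Theta'+\Theta)=pD-\Phi.\tag{1.3c}$$
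This is an analytic ODE for the *state* $(P,U,U',\Theta,\Theta')$ on the *phase space* $r,P,w>0$. It is invariant under
$$
(P,U,\Theta)\mapsto\big(\ell^2P(\ell r),\ \ell^{-1}U(\ell r),\ \ell^{-2}\Theta(\ell r)\big),\qquad \ell>0.\tag{1.4}
$$
The size of the data is therefore measured by $P_\infty U_\infty$ and $P_\infty^2\Theta_\infty$.

**Definition.** An *expander* with data $(P_\infty,U_\infty,\Theta_\infty)$, $P_\infty>0$, is a solution of (1.3) with $P,w,\Theta>0$ on $(0,\infty)$ such that:

* **(E1)** $P\in C^0$, $U\in C^1$, $\Theta\in C^2$ up to $r=0$, with $U(0)=\Theta'(0)=0$, $U'(0)<\frac12$ and $\Theta(0)>0$.
* **(E2)** As $r\to\infty$, we have $U'=O(r^{-2})$, $\Theta'=O(r^{-3})$ and
$$P=P_\infty+O(r^{-2}),\qquad U=\frac{U_\infty}r+O(r^{-3}),\qquad \Theta=\frac{\Theta_\infty}{r^2}+O(r^{-4}).$$

The corresponding flow has bounded density, and
$$|u|+\theta^{1/2}+|\nabla u|^{1/2}+|\nabla\theta|^{1/3}\le C(|x|+\sqrt t)^{-1}.$$
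It is analytic for $x\ne0$, and a cutoff at $x=0$ shows that it solves (1.1) in distributions. For $d\ge3$, dominated convergence shows that $(\rho,\rho u,\rho e)$ attains the data (1.2) in $L^1_{\rm loc}$.

### Previous results

Germain and Iwabuchi [GI] constructed two families of expanders for $d\geq3$. The first is a two-parameter family of smooth solutions, whose data lie on a surface and have small Mach number. The second is a three-parameter family with vacuum at the origin. In both, $P_\infty U_\infty$ and $P_\infty^2\Theta_\infty$ are small. To my knowledge these remain the best existence results for (1.1)–(1.2).

Germain, Iwabuchi and Léger constructed small cavitating expanders for density-dependent viscosity [GIL1] and excluded classes of backward self-similar solutions [GIL2]. Large expanders are known for the incompressible equations, by Jia and Šverák [JS] in dimension three and by [AGKR, GLX, LZZ] in other dimensions. For (1.1), smooth radial solutions can blow up for certain adiabatic exponents [GH], so one cannot appeal to a general radial regularity theory.

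The case $d=2$ was excluded in [GI]. It corresponds to the classical cylindrical point explosion [K], for which Troyanova and Tupchiev [TT] constructed and justified asymptotic expansions in the viscosity and conductivity.

### New results

**Theorem 1 (all radial data).** *Let $d\ge3$. For every $P_\infty>0$, $U_\infty\in\mathbb R$ and $\Theta_\infty\ge0$ with $(U_\infty,\Theta_\infty)\ne(0,0)$, there is an expander with these data.*

The omitted data give the constant solution $(P_\infty,0,0)$.

The Mach number of (1.2) is $\mathrm{Ma}=|U_\infty|/\sqrt{\gamma R\Theta_\infty}$, where $\gamma=1+R/c_v$. The next result continues the smooth family of [GI] until the initial temperature reaches zero.

**Theorem 2 (smooth expanders at every Mach number).** *Let $d\ge3$. There are $\sigma_*\in(0,1)$ and expanders indexed by $0<\sigma\le\sigma_*$, with $P(0)=1$ and $\Theta(0)=\nu\sigma/R$, with the following properties.*

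1. *The flows are real analytic on $\mathbb R^d$ for $t>0$, and $\inf P>0$.*
2. *The data depend continuously on $\sigma$, and $\mathrm{Ma}\to0$ as $\sigma\to0$.*
3. *$\Theta_\infty>0$ for $\sigma<\sigma_*$, while $\Theta_\infty=0$ and $U_\infty<0$ at $\sigma_*$.*

*By (1.4), analytic expanders thus exist for every $P_\infty>0$ and every $\mathrm{Ma}\in(0,\infty]$.*

**Theorem 3 (structure).** *For an arbitrary expander in dimension $d\geq2$, set*
$$G_0=\tfrac12P_\infty U_\infty-(d-1)\int_0^\infty PU^2\,\frac{dr}r .$$

1. *$U$ changes sign at most once, and only from positive to negative.*
2. *As $r\to0$,*
$$
P(r)\sim\begin{cases}|G_0|/(R\Theta(0)),&G_0<0,\\[2pt] \nu/\big(2R\Theta(0)\log\frac1r\big),&G_0=0,\\[2pt] c\,r^{2d\alpha/(1-2\alpha)},&G_0>0,\end{cases}
$$
*where in the last case $c>0$ and $\alpha=G_0/(d\nu)<\frac12$.*
3. *If $G_0<0$ and $k$ is an integer with $0\le k<2|G_0|/\nu$, then $(\rho,u,\theta)(t)\in C^k\times C^{k+1}\times C^{k+2}$ on $\mathbb R^d$. This applies whenever $P_\infty U_\infty\le-k\nu$. In particular, there is no vacuum when $U_\infty\le0$.*
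4. *Let $d\ge3$ and $0<\beta\le1$. If $U_\infty>0$ and $P_\infty^2(U_\infty^2+\Theta_\infty)$ is sufficiently small, depending on $\beta$ and the constants in (1.1), then $P$ is not $\beta$-Hölder continuous at $0$.*

By part 4, continuity of the density in Theorem 1 cannot be improved to any Hölder exponent independent of the data.

**Theorem 4 (dimension two).** *Let $d=2$. Every expander has $U_\infty=\Theta_\infty=0$. For all $P_\infty,e_0>0$ there is an expander with $(\rho,\rho u,\rho e)\to(P_\infty,0,e_0\delta_0)$ as $t\to0$.*

We do not address uniqueness or non-radial data.

**Method.** As in [JS], we combine estimates near spatial infinity with degree theory. We remove a small ball, as Hoff and Jenssen do [HJ], and we use the effective viscous flux $G$ familiar from [H]. Identities (2.3) and (2.6) below are forms of the integrated equations of [GI].

The main new ingredients are in Section 3. The entropy and virial identities show that a negative velocity can never return to zero. In the inflow region, the kinetic energy is then controlled, up to a logarithm, by the temperature at the stagnation point. This rules out concentration at the origin.

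## 2. Identities and the far field

In Sections 2–5, $d\ge2$ is a real parameter. Constants $c,C>0$ may depend on the physical constants and on the quantities named in each statement, but never on $\varepsilon$ or $L$. A constant is *uniform* if it can be chosen the same on each compact subset of $\{(d,\lambda):d\ge2,\ 2\mu+d\lambda\ge0\}$. On this set $\nu\ge\mu$ and $\Phi\ge\mu r^2|(U/r)'|^2$.

Let $0\le\varepsilon\le1<L$. A *positive solution on $[\varepsilon,L]$* is a solution of (1.3) with $P,w,\Theta>0$ for $r>0$. We require (E1) if $\varepsilon=0$, and
$$
U(\varepsilon)=0,\qquad \kappa\Theta'(\varepsilon)=-\frac{c_v\varepsilon}{d}P(\varepsilon)\Theta(\varepsilon)\tag{2.1}
$$
if $\varepsilon>0$. Extend $P,U,\Theta$ to $[0,\varepsilon]$ by their values at $\varepsilon$, and define
$$
E=\tfrac12U^2+c_v\Theta,\quad m=\int_0^rPs^{d-1}ds,\quad \mathcal E=\int_0^rPEs^{d-1}ds,\quad Q=d\,r^{-d}m,
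$$
$$
b=Pw,\quad H=G+bU,\quad Y=\kappa\Theta+\tfrac\nu2U^2,\quad K=Y+\tfrac12r^{2-d}\mathcal E .
$$
Thus $Q$ is the mean density in the ball of radius $r$. On $[\varepsilon,L]$ we have
$$b=\tfrac d2r^{1-d}m=\tfrac r2Q,\qquad Q'=\frac dr(P-Q)=\frac{2d\,PU}{r^2},\tag{2.2}$$
$$\nu D+bU=H+p,\qquad H'=(d-1)\frac{PU^2}r,\tag{2.3}$$
$$\kappa\Theta'+GU-2\mu(d-1)\frac{U^2}r+bE=\frac{d-2}2r^{1-d}\mathcal E,\tag{2.4}$$
$$Y'+bE=\frac{d-2}2r^{1-d}\mathcal E+pU-\lambda(d-1)\frac{U^2}r,\tag{2.5}$$
$$K'=U(PE+p)-\lambda(d-1)\frac{U^2}r.\tag{2.6}$$

To verify these, write $\operatorname{div}f=r^{1-d}(r^{d-1}f)'$. Equation (1.3a) gives $\operatorname{div}b=\frac d2P$. This implies (2.2) and $b'=P(\frac12+(d-1)U/r)$, and then (1.3b) gives (2.3). Since $\Phi=\nu D^2-2\mu(d-1)\operatorname{div}(U^2/r)$, the divergence of the left side of (2.4) is
$$\kappa\Delta\Theta+\Phi-pD+G'U+\tfrac d2PE+bE'=\tfrac{d-2}2PE .$$
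The integration constants in (2.2) and (2.4) vanish by (2.1) or (E1). Identity (2.5) is (2.4) rewritten, and (2.6) follows from it.

For the entropy inequality, put
$$\phi=\log\Theta,\qquad S=\kappa r^{d-1}\phi'+\tfrac d2Rm\log(1-2U/r).$$
Multiplying (1.3c) by $r^{d-1}/\Theta$ gives
$$
(\kappa r^{d-1}\phi')'+c_v\big(\tfrac d2m\phi'+m'\big)+r^{d-1}\Big(\kappa\phi'^2+\frac\Phi\Theta\Big)=\tfrac d2Rm(\log P)'.
$$
With $y=P/Q=(1-2U/r)^{-1}$, identity (2.2) gives
$$(m\log y)'=m(\log P)'+m'(\log y-1+1/y)\ge m(\log P)'.$$
Hence
$$
S'+\tfrac d2c_vm\phi'+r^{d-1}\Big(\kappa\phi'^2+\frac\Phi\Theta\Big)\le0.\tag{2.7}
$$

Equations (1.3a) and (1.3b) also give
$$
\nu D'=\Big(\frac pw-b\Big)D+RP\Theta'+PU\Big(\frac{d-2}2-(d-1)\frac Ur\Big).\tag{2.8}
$$

Finally, the strong maximum principle applies to (1.3c): if $\Theta\ge0$ on an interval and vanishes at an interior point, then $\Theta\equiv\Phi\equiv0$ there.

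A subscript $L$ denotes the value at $r=L$.

**Lemma 5 (far field).** *Given $\Lambda\ge1$, there are uniform constants $r_0\ge2$ and $C$ with the following property. If a positive solution on $[\varepsilon,L]$, $L\ge r_0$, satisfies*
$$\Lambda^{-1}\le Q_L\le\Lambda,\qquad |H_L|\le\Lambda,\qquad K_L\le\Lambda,\tag{2.9}$$
*then on $[r_0,L]$*
$$\tfrac12Q_L\le Q\le2Q_L,\qquad \tfrac12K_L\le K\le2K_L,\qquad |U|\le r/4,$$
$$|P-Q_L|+|Q-Q_L|+|H-H_L|+|K-K_L|+|U'|+r|\Theta'|\le Cr^{-2},$$
$$\Big|U-\frac{2H_L}{Q_Lr}\Big|\le \frac C{r^3},\qquad\Big|c_v\Theta-\frac{2\big((d-2)Q_LK_L-H_L^2\big)}{Q_L^2r^2}\Big|\le \frac C{r^4}.$$

*Proof.* Let $[r_1,L]\subset[r_0,L]$ be the largest interval on which $K\le2K_L$ and $\frac12Q_L\le Q\le2Q_L$. There $\nu U^2\le4\Lambda$. For large $r_0$ this gives $|U|\le r/4$, so $P=Q/(1-2U/r)$ lies between positive constants. Since $\mathcal E\le4K_Lr^{d-2}$, integration by parts gives
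$$\int_r^LPE\,s^{-j}ds=\int_r^Ls^{1-d-j}\mathcal E'\,ds\le CK_Lr^{-1-j},\qquad j=0,1.$$
From (2.6), (2.3), (2.2) and Cauchy–Schwarz we obtain
$$|K-K_L|\le CK_L/r,\qquad |H-H_L|+|Q-Q_L|\le Cr^{-2},$$
with $C$ independent of $r_0$. For large $r_0$ this forces $r_1=r_0$ and proves the first line of estimates.

We now use a consequence of Duhamel's formula: if $f'+qf=O(r^{1-j})$, $q\ge cr$ and $f(r_0)=O(1)$, then $f=O(r^{-j})$.

Applied to (2.3), it gives $U=O(1/r)$. Since $E=(c_v/\kappa)Y+O(U^2)$, applying it to (2.5) gives $Y=O(r^{-2})$. Thus $P-Q_L=O(r^{-2})$ and, by (2.6), $K-K_L=O(r^{-2})$. Equation (2.3) now reads
$$\nu U'+\tfrac12Q_LrU=H_L+O(r^{-2}).$$
Duhamel's formula for $U-2H_L/(Q_Lr)$ gives the estimate for $U$, and the equation then bounds $U'$. In the same way, (2.5) becomes
$$\kappa\Theta'+\tfrac12c_vQ_Lr\Theta=\frac{(d-2)K_L-H_L^2/Q_L}r+O(r^{-3}),$$
which gives the estimates for $\Theta$ and $\Theta'$. ∎

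## 3. The inflow region

**Lemma 6 (at most one sign change).** *Consider a positive solution on $[\varepsilon,L]$ with $\Theta'<0$ immediately to the right of $\varepsilon$; this is automatic if $\varepsilon>0$. Either $U\ge0$ throughout, or there is $a\in[\varepsilon,L)$ such that*
$$U\ge0\text{ on }[\varepsilon,a],\quad U<0\text{ on }(a,L],\quad\Theta'(a)\le0,\quad\Theta\le\Theta(a)\text{ on }[a,L].$$

*Proof.* **Step 1.** Suppose $U(a)=0$, $\Theta'(a)\le0$ and $U<0$ on $(a,z)$. We show that $\Theta\le\Theta(a)$ on $[a,z]$ and that $U(z)<0$.

Set $J(r)=\int_a^rm\phi'\,ds$. We have $S(a)\le0$, and $S\ge\kappa r^{d-1}\phi'$ on $[a,z]$. Integrating (2.7) gives $\kappa r^{d-1}\phi'+\frac d2c_vJ\le0$, that is,
$$\kappa J'+c_vbJ\le0 .$$
Hence $J\le0$, and
$$\phi(r)-\phi(a)=\frac{J(r)}{m(r)}+\int_a^r\frac{Jm'}{m^2}\,ds\le0 .$$

After integration by parts, $J(z)\le0$ reads
$$m(z)\phi(z)\le m(a)\phi(a)+\int_a^z\phi\,m'\,dr .$$
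Jensen's inequality for the probability measure $(m(a)\delta_a+m'dr)/m(z)$ yields
$$[m\Theta]_a^z-\int_a^z\Theta m'\,dr\le0.\tag{3.1}$$

On the other hand, (2.3) gives the virial identity
$$\Big(\frac{r^dH}d-\nu r^{d-1}U\Big)'=m'\Big(\frac r2U-\frac{U^2}d-R\Theta\Big).$$
At a zero of $U$ we have $H=\nu U'-p$ and $r^dp/d=Rm\Theta$. If $U(z)=0$, it follows that
$$
\frac\nu d\big[r^dU'\big]_a^z=R\Big([m\Theta]_a^z-\int_a^z\Theta m'dr\Big)+\int_a^z\Big(\frac r2U-\frac{U^2}d\Big)m'dr<0 .
$$
This contradicts $U'(a)\le0\le U'(z)$.

**Step 2.** Suppose $U<0$ somewhere, and let $a=\inf\{U<0\}$. If $a=\varepsilon$, Step 1 shows that every component of $\{U<0\}$ starting near $\varepsilon$ extends to and includes $L$. So this set is $(\varepsilon,L]$, and the lemma follows.

If $a>\varepsilon$, analyticity shows that $U<0$ just to the right of $a$. It remains to prove $\Theta'(a)\le0$. Otherwise there is $r_*\in(\varepsilon,a)$ with $\phi'(r_*)=0$ and $\phi'>0$ on $(r_*,a]$. Since $U(r_*)\ge0$, we have $S(r_*)\le0$. By (2.7), $S$ decreases on $[r_*,a]$. This contradicts $S(a)=\kappa a^{d-1}\phi'(a)>0$. ∎

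**Lemma 7 (velocity bound).** *In the second case of Lemma 6, put $T=\Theta(a)$ and $h=-H(a)$. Then*
$$p(a)\le h,\qquad |U|\le\frac{hr}{d\nu}\ \text{ on }[a,L],\qquad (d-2)\mathcal E(a)\le d\,c_vT\,m(a).\tag{3.2}$$
*There is $C_*$, depending only on the physical constants, such that if $L^2Q_L\ge C_*$, then*
$$M:=\max_{[a,L]}Y\le C_*T\log(2+h).\tag{3.3}$$

*Proof.* The first bound in (3.2) is $U'(a)\le0$. The second follows from (2.3), which gives $\nu D\ge-h$ on $[a,L]$. The third follows from (2.4) and $\Theta'(a)\le0$.

For (3.3) we may assume $M\ge C_1T$, with $C_1\ge2\kappa$ large. The maximum is then attained at some $r_1>a$, and $Y'(r_1)\ge0$. On $[a,L]$ we have $|E-Y/\nu|\le CT$. With (3.2) and (2.2), this gives
$$\frac{d-2}2r_1^{1-d}\mathcal E(r_1)\le b(r_1)\Big(\frac{d-2}d\,\frac M\nu+CT\Big).$$
Since $pU\le0$, equation (2.5) yields
$$0\le Y'(r_1)\le b(r_1)\Big(-\frac{2M}{d\nu}+CT\Big)+\frac{CM}{r_1}.$$
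For large $C_1$ we conclude that $r_1^2Q(r_1)\le C$. Now $Q$ decreases on $[a,L]$. Hence $4r_1\le L$ if $C_*$ is large, and $m\le Cr_1^{d-2}$ on $[a,4r_1]$.

Take a cutoff $0\le\chi\le1$ supported in $[r_1/2,4r_1]$, equal to $1$ on $[r_1,3r_1]$, with $|\chi'|\le C/r_1$. Multiply (2.7) by $\chi^2$, integrate over $[a,L]$, and use $S(a)\le0$:
$$\int_a^L\chi^2r^{d-1}\Big(\kappa\phi'^2+\frac\Phi\Theta\Big)dr\le\int_a^L\Big(2\chi\chi'S-\tfrac d2c_v\chi^2m\phi'\Big)dr.$$
By Young's inequality, the terms containing $\phi'$ are absorbed at the cost of
$$C\int(\chi'^2r^{d-1}+\chi^2m^2r^{1-d})\,dr\le Cr_1^{d-2}.$$
The logarithm in $S$ is at most $C\log(2+h)$ by (3.2). Since $\Theta\le T$ and $\Phi\ge\mu r^2|(U/r)'|^2$, we obtain
$$r_1^3\int_{r_1}^{3r_1}|(U/r)'|^2dr\le CT\log(2+h).\tag{3.4}$$

Finally, $U(r_1)^2\ge M/\nu$ and $U(3r_1)^2\le2M/\nu$. Therefore
$$\frac{|U(r_1)|}{r_1}-\frac{|U(3r_1)|}{3r_1}\ge\Big(1-\frac{\sqrt2}3\Big)\frac{\sqrt{M/\nu}}{r_1}.$$
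By Cauchy–Schwarz, the left side of (3.4) is at least $cM$. ∎

## 4. Interior estimates

**Proposition 8.** *Let $\Lambda\ge1$ and $k_0>0$. Consider a positive solution on $[\varepsilon,L]$, with $\varepsilon>0$ and $L\ge\max(r_0+2,\sqrt{C_*})$, satisfying (2.9), $Q_L=1$ and $K_L\ge k_0$. Assume that $d>2$ or $U(L)\ge0$. Then on $[\varepsilon,r_0+1]$*
$$
cr^C\le P\le C,\quad c\le\Theta\le C,\quad w\ge cr,\quad |U'|\le C,\quad |U|+|\Theta'|\le Cr.\tag{4.1}
$$
*If $U(L)\ge0$, the constants are uniform.*

*Proof.* Put $r_2=r_0+1$.

**Step 1: $Q\le C$ and $|U|\le Cr$.** If $U(L)\ge0$, Lemma 6 gives $0\le U<r/2$, and (2.2) gives $Q\le1$.

Otherwise, use the notation of Lemma 7 and put $N=\max Q=Q(a)=P(a)$. By (3.2) and $U<r/2$, it suffices to bound $h$ and $N$. If $a\ge r_0$, Lemma 5 does this.

Let $a<r_0$. Since $d>2$, $\kappa T\le M$ and $m(r_0)\le C$, (3.2) gives $\mathcal E(r_0)\le CM$. Thus $k_0/2\le K(r_0)\le CM$. Together with (3.2) and (3.3), this yields
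$$M\ge c,\qquad N\le\frac h{RT}\le\frac{Ch\log(2+h)}M.$$
On $[a,r_0]$ we have $Q\le\min(N,Cr^{-d})$. Also $|U|\le w$ there, so $PU^2/r\le Q|U|/2$. By (2.3),
$$
\begin{aligned}
h&\le C+C\sqrt M\int_a^{r_0}Q\,dr\le C+C\sqrt M\,N^{1-1/d}\\
&\le C+CM^{\frac1d-\frac12}\big(h\log(2+h)\big)^{1-1/d}.
\end{aligned}
$$
The factor $M^{1/d-1/2}$ is bounded. Hence $h\le C$, and then $N\le C$.

**Step 2: $\Theta\le C$ and $|\Theta'|\le Cr$.** Since $P=Q+rQ'/d$, integration by parts gives
$$\int_0^rsP\,ds\le Cr^2.\tag{4.2}$$
By (2.3), $H$ and $G=H-bU$ are bounded on $[\varepsilon,r_2]$. By (2.6), $|K'|\le CrPK+Cr$. Gronwall's inequality, applied backwards from $r_2$, gives $K\le C$. Thus $E\le C$ and $\mathcal E\le Cr^d$, and (2.4) gives $|\Theta'|\le Cr$.

**Step 3: $p+|D|+|U'|\le C$.** We have
$$wp'=Rb\Theta'+p(p+G)/\nu,$$
which is positive wherever $p$ exceeds a fixed constant. Since $p(r_2)\le C$, the pressure is bounded on $[\varepsilon,r_2]$. So are $D=(G+p)/\nu$ and $U'=D-(d-1)U/r$.

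**Step 4: $\Theta\ge c$ and $P\le C$.** By (1.3c), the function $q=\kappa r^{d-1}\phi'$ satisfies
$$q'+\frac{c_v}\kappa bq\le(RD-c_v)m'\le Cm',\qquad q(\varepsilon)<0.$$
So $q\le Cm$, $\phi'\le Cr$, and $\Theta\ge c\,\Theta(r_2)$ on $[\varepsilon,r_2]$.

Suppose $\Theta_j(r_2)\to0$ along a sequence of solutions satisfying the hypotheses. For the uniformity claim, we allow $(d,\lambda)$ to vary and converge. By Lemma 5, a subsequence of the states converges on $[r_0,r_0+2]$ to a solution with $\Theta\ge0$ and $\Theta(r_2)=0$.

The maximum principle gives $\Theta\equiv\Phi\equiv0$, so $U=\alpha r$ with $\alpha<\frac12$. Equation (1.3b) gives $\alpha(1-\alpha)=0$, so $\alpha=0$. The limit is thus a constant state $(P_*,0,0)$, which solves (1.3) on all of $(0,\infty)$.

By continuous dependence, the extended functions $E_j$ tend to $0$ uniformly on $[\delta,r_2]$ for each $\delta>0$. Since $\mathcal E_j(\delta)\le C\delta^d$, we get $K_j(r_2)\to0$. This contradicts $K_j(r_2)\ge k_0/2$. Hence $\Theta\ge c$, and $P=p/(R\Theta)\le C$.

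**Step 5: $w\ge cr$ and $P\ge cr^C$.** Let $v=U/r$, so that $v(\varepsilon)=0$ and $v(r_2)\le\frac14$. If $\max v>\frac14$, the maximum is interior. At that point
$$D=d\,v\ge d/4,\qquad D'=rv''\le0.$$
By (2.8) and the previous steps, $R\Theta D/w\le C$ there. So $w\ge c$ at that point, and $\frac12-\max v\ge c/r_2$. This proves $w\ge cr$. Finally, $|P'/P|=|D|/w\le C/r$ gives $P\ge cr^C$. ∎

## 5. Existence on an annulus

**Proposition 9.** *Let $d>2$, $A\in\mathbb R$ and $B>0$, and let*
$$k_\infty=\frac{c_vB+A^2/2}{2(d-2)},\qquad\Lambda\ge1+|A|+k_\infty.$$
*For all large $L$ and all $\varepsilon\in(0,1]$, there is a positive solution on $[\varepsilon,L]$ satisfying (2.9) and*
$$Q_L=1,\qquad U(L)=A/L,\qquad\Theta(L)=B/L^2.$$
*Moreover, $H_L\to A/2$ and $K_L\to k_\infty$ as $L\to\infty$, uniformly in $\varepsilon$.*

*Proof.* Solutions of (1.3) and (2.1) are parametrized by $\xi=(P(\varepsilon),U'(\varepsilon),\Theta(\varepsilon))$. On the open set of $\xi$ for which the solution stays in the phase space up to $L$, define the smooth map
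$$\Psi(\xi)=(Q_L,U(L),\Theta(L)).$$
Let $\Omega$ be the open subset on which $\Theta>0$ on $[\varepsilon,L]$, $|H_L|<\Lambda$ and $K_L<\Lambda$. For $0<\tau\le1$, put $y_\tau=(1,\tau A/L,\tau B/L^2)$.

**Compactness.** If a positive solution satisfies (2.9) and $\Psi(\xi)=y_\tau$, then Lemma 5 at $r=L$ gives
$$
|H_L-\tau A/2|+\big|2(d-2)K_L-\tau c_vB-\tau^2A^2/2\big|\le CL^{-2}.\tag{5.1}
$$
Fix $L$ so large that Proposition 8 applies and (5.1) forces $|H_L|,K_L<\Lambda$.

For $\tau_0>0$, we claim that
$$\{(\xi,\tau)\in\Omega\times[\tau_0,1]:\Psi(\xi)=y_\tau\}$$
is compact. On this set $K_L\ge\kappa\tau_0B/L^2$. By Lemma 5 and Proposition 8, the trajectories lie in a compact subset of the phase space. Any limit trajectory has $\Theta\ge0$, with strict inequality at both ends, so it is a positive solution by the maximum principle. By (5.1), its parameter lies in $\Omega$.

The Brouwer degree $\deg(\Psi,\Omega,y_\tau)$ is therefore defined and independent of $\tau\in(0,1]$.

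**Localization as $\tau\to0$.** Let $\xi_j\in\Omega$ and $\Psi(\xi_j)=y_{\tau_j}$, with $\tau_j\to0$. By Lemma 5, a subsequence of the states converges on $[r_0,L]$. The limit has $\Theta\ge0$ and $U(L)=\Theta(L)=0$, so $\Theta'(L)\le0$. By (2.4),
$$0\le\tfrac{d-2}2L^{1-d}\mathcal E_j(L)\to\kappa\Theta'(L)\le0.$$
Thus $\mathcal E_j(L)\to0$, and the limit is $(P,U,\Theta)=(1,0,0)$. Continuous dependence, backwards to $\varepsilon$, shows that $\xi_j\to\xi_0:=(1,0,0)$.

**The local degree.** Denote by a dot a solution of the linearization at $\xi_0$. The function $\dot\Theta$ solves a decoupled homogeneous equation and is determined by $\dot\Theta(\varepsilon)$. Identities (2.2)–(2.4) do not require $\Theta>0$, and the last of them gives
$$\kappa\dot\Theta'+\tfrac12c_vr\dot\Theta=\tfrac{d-2}2c_vr^{1-d}\int_0^r\dot\Theta s^{d-1}ds .$$
If $\dot\Theta(\varepsilon)>0$, then $\dot\Theta>0$ throughout, since at a first zero we would have $\dot\Theta'>0$.

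If $\dot\Theta\equiv0$, then (2.3) gives
$$\nu\dot U'+\Big(\frac r2+\frac{\nu(d-1)}r\Big)\dot U=\nu\dot U'(\varepsilon),\qquad\dot U(\varepsilon)=0,$$
so $\dot U(L)$ has the sign of $\dot U'(\varepsilon)$. If also $\dot U\equiv0$, then $\dot Q_L=\dot P(\varepsilon)$. Thus $\Psi'(\xi_0)$ is triangular with positive diagonal.

For small $\tau$, the equation $\Psi(\xi)=y_\tau$ therefore has exactly one solution near $\xi_0$. Its temperature is $\tau\dot\Theta+O(\tau^2)$ with $\dot\Theta(L)=B/L^2>0$, so it belongs to $\Omega$. The degree is $1$, and a solution exists at $\tau=1$. The last assertion follows from (5.1). ∎

## 6. The origin and the proofs of Theorems 1, 3 and 4

**Lemma 10.** *A solution of (1.3) satisfying (4.1) on $(0,1]$ satisfies (E1). The limit $G_0=G(0^+)$ exists, and the asymptotics in Theorem 3(2) hold with this value.*

*Proof.* Since $G',\Theta'=O(r)$, we have $G=G_0+O(r^2)$ and $\Theta=\Theta_0+O(r^2)$ with $\Theta_0>0$. Set $V=1/P$ and $\zeta=\int_r^1ds/w$, which is comparable to $\log(1/r)$. Equation (1.3a) becomes linear:
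$$-\nu wV'=\nu\,\partial_\zeta V=GV+R\Theta.\tag{6.1}$$
Its coefficients converge exponentially as $\zeta\to\infty$. Variation of constants gives
$$V\to\frac{R\Theta_0}{|G_0|},\qquad V\sim\frac{R\Theta_0}\nu\zeta,\qquad V\sim c\,e^{G_0\zeta/\nu}$$
for $G_0<0$, $G_0=0$ and $G_0>0$ respectively.

So $P$ is continuous at $0$, and $D\to\max(G_0,0)/\nu$. The formulas
$$\frac Ur=\int_0^1D(rs)s^{d-1}ds,\qquad U'=D-(d-1)\frac Ur\tag{6.2}$$
show that $U\in C^1$, with $U'(0)=\alpha:=\max(G_0,0)/(d\nu)$. We have $\alpha<\frac12$ because $w\ge cr$. By (1.3c), $\Delta\Theta$ is continuous at $0$. Formulas (6.2) with $(\Theta',\Delta\Theta)$ in place of $(U,D)$ give $\Theta\in C^2$.

If $G_0=0$, then $\zeta\sim2\log(1/r)$. If $G_0>0$, then $P=O(r^\eta)$ for some $\eta\in(0,2]$. Hence $w=(\frac12-\alpha)r+O(r^{1+\eta})$, and $\zeta-\frac2{1-2\alpha}\log\frac1r$ converges. The stated asymptotics follow. ∎

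### Proof of Theorem 1

By (1.4) we may assume $P_\infty=1$. Apply Proposition 9 with $A=U_\infty$, $B_j=\Theta_\infty+1/j$, $\varepsilon_j=1/j$ and a fixed $\Lambda$. Choose $L_j\to\infty$ so that
$$H_{L_j}\to\frac{U_\infty}2,\qquad K_{L_j}\to\frac{c_v\Theta_\infty+U_\infty^2/2}{2(d-2)}>0 .$$
Lemma 5 and Proposition 8 hold with constants independent of $j$. A subsequence of the states thus converges locally uniformly on $(0,\infty)$ to a solution of (1.3) with $P,w>0$.

The limit satisfies (4.1), and hence (E1) by Lemma 10. Its temperature is positive everywhere by the maximum principle. The estimates of Lemma 5 pass to the limit and give (E2) with the prescribed data. ∎

### Proof of Theorem 4

For $d=2$, multiply (2.4) by $r$ and let $r\to\infty$. This gives $c_v\Theta_\infty+U_\infty^2/2=0$, which proves the first assertion.

For existence, normalize $P_\infty=1$ by (1.4). Apply Proposition 9 with
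$$d_j=2+\tfrac1j,\quad\lambda_j=\max(\lambda,-2\mu/d_j),\quad A=0,\quad c_vB_j=\frac{(d_j-2)e_0}{2\pi},\quad\varepsilon_j=\tfrac1j.$$
Then $k_\infty=e_0/(4\pi)$ for all $j$, so $\Lambda$ can be fixed. Choose $L_j\to\infty$ so that $H_{L_j}\to0$ and $K_{L_j}\to k_\infty$.

Since $U(L_j)=0$, the constants in Lemma 5 and Proposition 8 are uniform. As above, a subsequence converges to an expander in dimension two with $K(\infty)=k_\infty$. Hence $2\pi\mathcal E(\infty)=e_0$, and
$$\rho e=t^{-1}(PE)(|x|/\sqrt t)\to e_0\delta_0 .$$
The limits of $\rho$ and $\rho u$ follow by dominated convergence. ∎

### Proof of Theorem 3

By (E2), $H(\infty)=P_\infty U_\infty/2$. So (2.3) identifies $G_0$ with $H(0)=G(0)$. Every expander satisfies (4.1) on $(0,1]$ for some constants, so Lemma 10 gives part 2.

**Part 1.** If $G_0\ge0$, then $H+p>0$ for $r>0$, and (2.3) gives $U>0$. If $G_0<0$, then $U'(0)=0$, and (1.3c) gives
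$$d\kappa\Theta''(0)=-c_vP(0)\Theta(0)<0.\tag{6.3}$$
Lemma 6 then applies for every $L$.

**Part 3.** Extend $P,G,\Theta$ evenly and $U$ oddly to $\mathbb R$. We show by induction that $P\in C^k$, $U,G\in C^{k+1}$ and $\Theta\in C^{k+2}$ for $k<2|G_0|/\nu$. The case $k=0$ is known.

Assume the claim for $k-1$, and differentiate (6.1) $k$ times in $r>0$. The function $f=V^{(k)}$ satisfies
$$\nu\,\partial_\zeta f=(G+k\nu w')f+g,$$
where $g$ is continuous on $\mathbb R$ and has the parity of $k$. The coefficient of $f$ tends to $G_0+k\nu/2<0$. Hence $f\to-g(0)/(G_0+k\nu/2)$ as $r\to0^+$. This limit is zero for odd $k$, so $V,P\in C^k(\mathbb R)$.

Now $D=(G+p)/\nu\in C^k$, and (6.2) gives $U/r,U'\in C^k$. Equations (1.3b) and (1.3c) give $G',\Delta\Theta\in C^k$, and hence $\Theta\in C^{k+2}$. This closes the induction.

An even $C^k$ function defines a $C^k$ radial function on $\mathbb R^d$, as one sees by subtracting its Taylor polynomial. The velocity is the gradient of the radial function defined by $\int_0^rU$. This gives the stated regularity.

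Finally, $U\not\equiv0$. Otherwise (1.3a) and (1.3b) would make $\Theta$ a positive constant, contrary to (E2). Thus $G_0<P_\infty U_\infty/2$, which proves the remaining assertions of part 3.

**Part 4.** Normalize $P_\infty=1$ and put $\delta=U_\infty^2+\Theta_\infty$. By the proof of part 1, $0\le U<r/2$. So $Q\le1$ and (4.2) holds. Lemma 5 with $L\to\infty$ gives $\mathcal E\le C\delta(1+r)^{d-2}$. Splitting the integral at $\eta\in(0,1)$, we get
$$\int_0^\infty PU^2\frac{dr}r\le C\eta^2+C\delta\eta^{-d}.$$
Hence $G_0\to0$ as $\delta\to0$, uniformly over expanders. If $G_0\ge0$, the claim follows from part 2.

Suppose $G_0<0$, $s_0:=2|G_0|/\nu<\beta$ and $P-P(0)=O(r^\beta)$. Then $D=O(r^\beta)$ and $U=O(r^{1+\beta})$. By (2.8) and (6.3), for small $r>0$,
$$\nu D'-\frac pwD=RP\Theta'+O(r^{1+\beta})<0.$$
So $DI$ is strictly decreasing near $0$, where $I=\exp\int_r^1\frac p{\nu w}\,ds=r^{-s_0+o(1)}$. Since $DI\to0$ at $0$, we get $D<0$ near $0$. This contradicts $U\ge0$. ∎

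## 7. The smooth branch: proof of Theorem 2

**Local solutions.** We use the classical Briot–Bouquet theorem in the following form. Suppose $F(y,Z,\sigma)$ and $Z_0(\sigma)$ are analytic, $F(0,Z_0(\sigma),\sigma)=0$, and $\partial_ZF$ has no positive integer eigenvalue at these points. Then $y\,\partial_yZ=F$ has a unique local analytic solution with $Z(0)=Z_0(\sigma)$, and it is jointly analytic in $(y,\sigma)$.

Take $y=r^2$ and $Z=(G,\Theta,P,v,g)$, where $v=U/r$ and $g=\Theta'/r$. With $D=(G+RP\Theta)/\nu$ and $U'=D-(d-1)v$, system (1.3) reads
$$rG'=-yP\big(\tfrac v2+(\tfrac12-v)U'\big),\qquad r\Theta'=yg,\qquad rP'=\frac{PD}{\frac12-v},\qquad rv'=D-d\,v,$$
$$\kappa rg'=-d\kappa g-c_vP\big(y(\tfrac12-v)g+\Theta\big)+pD-\Phi .$$
Put $\Theta_0=\nu\sigma/R$ and $Z_0=(-\nu\sigma,\Theta_0,1,0,-c_v\Theta_0/(d\kappa))$. Since $r\partial_r=2y\partial_y$, the Jacobian is triangular with eigenvalues $0,0,\sigma,-d/2,-d/2$.

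For $\sigma<1$ we obtain local solutions whose flows are analytic at $x=0$. For $0<\sigma<1$, (2.8) and (6.3) give
$$\Theta''(0)<0,\qquad D=-\frac{c_v\sigma}{2d\kappa(1-\sigma)}r^2+O(r^4).$$
Let $(0,L_\sigma)$ be the maximal interval on which the solution exists with $P,w,\Theta>0$.

**Bounds.** As long as $D\le0$, (1.3c) gives
$$\kappa(r^{d-1}\Theta')'+c_vb\,r^{d-1}\Theta'\le-c_vr^{d-1}P\Theta,\tag{7.1}$$
so $\Theta'<0$. At a first positive zero of $D$ we would have $U<0$, and (2.8) would give $D'<0$, which is impossible. Thus $D,U,P',\Theta'<0$ on $(0,L_\sigma)$.

Now $0>\nu D=H+p+b|U|$ and $H\ge-\nu\sigma$. Therefore
$$P\le Q\le1,\quad |H|\le\nu\sigma,\quad |D|\le\sigma,\quad |U|\le\min\Big(\frac{\sigma r}d,\frac{2\nu\sigma}{rQ}\Big).\tag{7.2}$$
By (2.2),
$$-\frac{rQ'}Q=\frac{d\,|U|}w\le\min\Big(\frac{2d}{d+2},\frac{4d\nu}{r^2Q}\Big).$$

Fix $\bar\sigma<1$ and let $0<\sigma\le\bar\sigma$. The local theory gives $Q\ge\frac12$ on a fixed interval $[0,\eta]$. Beyond $\eta$, the first bound gives $r^2Q\ge cr^{4/(d+2)}$, and the second then gives $Q\ge c$. Hence $|U|\le C\sigma\min(r,1/r)$, and (2.6) gives $K\le C\sigma$. So Lemma 5 applies with a single $\Lambda$ for all $\sigma\le\bar\sigma$ and $r_0\le L<L_\sigma$.

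**A continuation criterion.** Put
$$\Gamma=(d-2)Q(K-Y)-H^2.$$
If $L_\sigma<\infty$, then (7.2), (1.3a) and (2.4) keep the state in a compact subset of the phase space near $L_\sigma$. The solution continues past $L_\sigma$, with $\Theta(L_\sigma)=0$ and $\Theta'(L_\sigma)\le0$. At that point (2.4) gives
$$\frac{(d-2)(K-Y)}r\le HU-\tfrac12bU^2\le\frac{H^2}{rQ},$$
so $\Gamma(L_\sigma)\le0$.

If $L_\sigma=\infty$, Lemma 5 shows that $Q,H,K$ converge at infinity at the rate $r^{-2}$, locally uniformly in $\sigma$. The solution is then an expander. Its data are continuous on $\{\sigma:L_\sigma=\infty\}$, and $\Gamma(\infty)=c_vP_\infty^2\Theta_\infty/2$. Consequently
$$\Sigma:=\{\sigma\in(0,1):L_\sigma=\infty,\ \Theta_\infty>0\}=\{\sigma\in(0,1):\Gamma(L_\sigma)>0\}.$$
Lemma 5 gives $|\Gamma(r)-\Gamma(L_\sigma)|\le Cr^{-2}$ for $r_0\le r<L_\sigma$. Together with continuous dependence on bounded intervals, this shows that $\Sigma$ is open.

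**Small $\sigma$.** By (2.6), $K=\kappa\nu\sigma/R+O(\sigma^2)$ on $[0,\min(r_0,L_\sigma)]$. With Lemma 5 this gives $K(L_\sigma)\ge c\sigma$. Also $Y(L_\sigma)+H(L_\sigma)^2=O(\sigma^2)$. So $\Gamma(L_\sigma)\ge c\sigma$ for small $\sigma$. Such $\sigma$ belong to $\Sigma$, and $\mathrm{Ma}^2=O(\sigma)$.

**The branch ends before $\sigma=1$.** Suppose $\sigma_j\to1$ and $L_{\sigma_j}=\infty$. We claim that $P_j(r_1)\to0$ for every $r_1>0$. By monotonicity it suffices to treat small $r_1$. By (7.2) and (2.4), $|\Theta_j'|\le Cr$ on $[0,1]$, so we may assume $\Theta_j\ge c$ on $[0,r_1]$.

If the claim fails, then $c\le P\le Q\le1$ on $[0,r_1]$ along a subsequence. Inequality (7.1) gives $\Theta'\le-cr$ there, and (2.8) gives
$$|D|'\ge\omega|D|+cr,\qquad\omega=\frac1\nu\Big(\frac pw-b\Big).$$
Using $p=\nu D-G$, $G=-\nu\sigma+O(r^2)$ and $\frac1w=\frac2r+\frac2d\frac{Q'}Q$, we find
$$\omega=\frac{2\sigma}r+\frac{P'}P+\frac{2\sigma}d\frac{Q'}Q+O(r).$$
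It follows that
$$|D_j(r_1)|\ge c\int_0^{r_1}\Big(\frac{r_1}s\Big)^{2\sigma_j}s\,ds=\frac{c\,r_1^2}{2-2\sigma_j}\to\infty.$$
This contradicts (7.2) and proves the claim.

By (1.3b) and dominated convergence, $G_j\to-\nu$ locally uniformly. Hence $D_j\to-1$ and $U_j\to-r/d$ pointwise on $(0,\infty)$. But Lemma 7, with $a=0$ and $L$ large, gives $\sup U_j^2\le C$ independently of $j$. This is a contradiction.

**The endpoint.** We have shown that $\Sigma$ has a component $(0,\sigma_*)$ with $\sigma_*<1$. If $L_{\sigma_*}$ were finite, continuous dependence would give $\Theta\ge0$ on both sides of $L_{\sigma_*}$, contradicting the maximum principle. So $L_{\sigma_*}=\infty$. Since $\sigma_*\notin\Sigma$, we have $\Theta_\infty=0$ and $\Gamma(\infty)=0$.

Lemma 5 gives $K(\infty)\ge K(r_0)/2>0$. Hence $H(\infty)\ne0$, and $U_\infty<0$. By continuity, the Mach number takes every value in $(0,\infty]$ along the branch. ∎
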